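\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\SP}{\mathbb{S}^2}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\WW}{\mathbb{W}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\tn}[1]{\lvert\!\lvert\!\lvert#1\rvert\!\rvert\!\rvert}

\begin{document}

\title{Coherent backscattering from a random potential in the kinetic regime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the scattering of a plane wave in $\RR^3$ by a Gaussian potential that fills a region of size $L$ comparable to the mean free path, with an arbitrarily weak absorption on the same scale. We prove that, as $L\to\infty$, the mean scattered intensity is given by radiative transfer, except in a cone of aperture $1/L$ around the backward direction. We find the profile of the intensity in this cone, and show that at its centre the multiple scattering contribution is exactly doubled. We also prove the Rayleigh law for the scattering amplitude. There is no restriction on the optical thickness of the medium.
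\end{abstract}

\maketitle

\section{Introduction and main theorems}

The mean intensity of a wave that has been scattered many times by a disordered medium is usually computed with the radiative transfer equation. This description fails near one direction. Experiments show a narrow peak of intensity around the direction opposite to the incident wave \cite{KI,vAL,WM}, known as coherent backscattering or weak localization. The accepted explanation is that, in that direction, each scattering path interferes constructively with the same path travelled backwards. The shape of the peak is then computed by keeping the ladder and the maximally crossed diagrams and discarding all the others \cite{TI,AWM,AM}.

The mathematical problem is to derive this effect from the equation for the waves. The transport equation has been obtained from random Schr\"odinger and wave equations in \cite{Sp,EY,LS}, and longer times have been reached in \cite{ESY,BDH}. These works concern macroscopic observables, which do not see a cone whose aperture tends to zero. Enhanced backscattering has been derived for random waveguides \cite{GS1} and for the paraxial approximation \cite{GS2}. For the backscattering amplitude of a random potential we mention \cite{CHL}, which deals with a regime where multiple scattering is negligible. As far as we know, the peak has not been derived from the full equation in an open medium in which all orders of scattering contribute. That is the purpose of this work.

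Let $\varphi\in C_c^\infty(\RR^3)$ be real and radial, let $W$ be a real white noise, and put $w=\varphi*W$. The covariance of $w$ is $C=\varphi*\varphi$. Let $a\in C_c^\infty(B)$ be real, where $B$ is the unit ball, and fix $\eps>0$. For large $L$ we consider
\begin{equation}\label{eq:model}
(-\Delta+q-k^2)u=0,\qquad q(x)=L^{-1/2}a(x/L)\,w(x),\qquad k^2=1+i\eps/L,
\end{equation}
with $\operatorname{Im}k>0$. The wavelength is of order one, while the size of the medium, the mean free path and the absorption length are of order $L$. Given $\theta\in\SP$, let $u_\theta$ be the solution with $u_\theta-e^{ik\theta\cdot x}\in H^2(\RR^3)$. Its far field in the direction $-\omega$ is, up to the factor $-1/4\pi$,
\[
A_L(\theta,\omega)=\int_{\RR^3}e^{ik\omega\cdot y}q(y)u_\theta(y)\,dy .
\]
Thus $\omega=\theta$ is backscattering and $\omega=-\theta$ is forward scattering.

We now introduce the quantities of radiative transfer. With $\widehat f(\xi)=\int e^{-ix\cdot\xi}f\,dx$, the total cross section is
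\[
\sigma=\frac1{16\pi^2}\int_{\SP}\widehat C(v-v')\,dv'\qquad(v\in\SP),
\]
and the optical lengths are
\[
\tau(X,Y)=\int_{[X,Y]}(\eps+\sigma a^2)\,d\ell,\qquad
\tau_\theta(X)=\eps\,\theta\cdot X+\sigma\int_{-\infty}^0a^2(X+t\theta)\,dt .
\]
A path with collisions at $X_1,\dots,X_j$ has directions $v_0=\theta$, $v_i=(X_{i+1}-X_i)/|X_{i+1}-X_i|$ for $0<i<j$, and $v_j=-\omega$. Its weight is
\begin{equation}\label{eq:p}
p_j=e^{-\tau_\theta(X_1)-\tau_\omega(X_j)}\prod_{i=1}^ja(X_i)^2\,\widehat C(v_i-v_{i-1})\prod_{i=1}^{j-1}\frac{e^{-\tau(X_i,X_{i+1})}}{16\pi^2|X_{i+1}-X_i|^2}.
\end{equation}
The integral $\II_j(\theta,\omega)=\int p_j\,dX_1\cdots dX_j$ is the intensity that radiative transfer assigns to $j$ collisions.

\begin{theorem}[Coherent backscattering]\label{teo:main1}
Let $\theta\in\SP$, and let $\omega_L\in\SP$ converge to $\omega\neq-\theta$. Put $\kappa_L=L(\omega_L-\theta)$. If $|\kappa_L|\to\infty$, then
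\begin{equation}\label{eq:out}
\lim_{L\to\infty}L^{-2}\,\EE|A_L(\theta,\omega_L)|^2=\sum_{j\ge1}\II_j(\theta,\omega).
\end{equation}
If $\kappa_L\to\kappa\in\RR^3$, so that $\omega=\theta$, then
\begin{equation}\label{eq:cone}
\lim_{L\to\infty}L^{-2}\,\EE|A_L(\theta,\omega_L)|^2=\II_1(\theta,\theta)+\sum_{j\ge2}\int\big(1+\cos\kappa\cdot(X_j-X_1)\big)\,p_j .
\end{equation}
In particular, in exact backscattering the limit is
\[
\II^{B}(\theta):=\II_1(\theta,\theta)+2\sum_{j\ge2}\II_j(\theta,\theta).
\]
\end{theorem}

\begin{theorem}[Rayleigh law]\label{teo:main2}
In both cases of Theorem \ref{teo:main1}, $L^{-1}A_L(\theta,\omega_L)$ converges in law to a centred, circularly symmetric complex Gaussian variable, whose variance is the limit given there. Moreover, for every $\psi\in C(\SP)$,
\begin{equation}\label{eq:self}
L^{-2}\int_{\SP}\psi(\theta)|A_L(\theta,\theta)|^2\,d\theta\longrightarrow\int_{\SP}\psi(\theta)\,\II^B(\theta)\,d\theta\quad\text{in }L^1(\Omega),
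\end{equation}
where $\Omega$ is the probability space.
\end{theorem}

Theorem \ref{teo:main1} confirms the formula of the physics literature. If $a$ and $\varphi$ are not zero, then $\II_2>0$, because $\widehat\varphi$ is radial and entire. Hence \eqref{eq:cone} has a strict maximum at $\kappa=0$, and it tends to the radiative transfer value as $|\kappa|\to\infty$. No smallness of $a$ is assumed, so the medium may be many mean free paths thick. The constant $\eps$ may be as small as we like, but our proof does not cover $\eps=0$; see section \ref{sec:rem}.

Theorem \ref{teo:main2} gives the classical statistics of a speckle pattern. Gaussian limits of this kind have been obtained for time dependent potentials \cite{BKR} and for paraxial waves \cite{BN}. By \eqref{eq:self}, the doubling can be seen in one realization of the medium after averaging over incident directions.

In the analysis of the Born series in \cite{Me}, the multiple dispersion operators are written as delta and principal value distributions acting on the radii of Ewald spheres. They are estimated first on each sphere and then in the radial variable. Finitely many terms are treated in this explicit way, and the rest by implicit resolvent bounds. Our argument also has an explicit and an implicit part, but in \eqref{eq:model} all orders of scattering have the same size, so we arrange the series by Wiener chaos, $A_L=\sum_{j\ge0}A_L^{[j]}$. The average of the double dispersion term is absorbed into an effective medium: its delta part gives $\sigma$, and its principal value part gives a phase. The reversal of paths, which is analogous to the symmetry $\xi\mapsto\eta-\xi$ of the Ewald spheres used in \cite{Me}, is responsible for the factor $2$.

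The main theorems follow from two results. In the first one, $\WW_j$ is the multiple Wiener integral of order $j$ with respect to the white noise $L^{3/2}W(LX)$.

\begin{theorem}\label{teo:expl}
Let $\omega_L\to\omega$ and $j\ge1$. Then $L^{-1}A_L^{[j]}(\theta,\omega_L)-\WW_j(F_j)\to0$ in $L^2(\Omega)$, where
\[
F_j=e^{iL\Phi_j}g_j,\qquad \Phi_j=\theta\cdot X_1+\sum_{i=1}^{j-1}|X_{i+1}-X_i|+\omega_L\cdot X_j .
\]
The function $g_j$, given in \eqref{eq:g}, does not depend on $L$ and satisfies $|g_j|^2=p_j$.
\end{theorem}

\begin{theorem}\label{teo:impl}
Uniformly in $\theta$ and $\omega$ we have $\sum_{j\ge1}j\,\EE|A_L^{[j]}|^2\lesssim L^2$. Also, $\EE A_L=O(L^{-N})$ for every $N$, uniformly for $|\theta+\omega|\ge c>0$.
\end{theorem}

To control the Green function we combine the non-commutative Khintchine inequality, Fourier restriction and Gaussian concentration. This combination comes from the work of Black, Drogin and Hern\'andez on the Anderson model \cite{BDH}. Controlling the tail of a chaos expansion by the Malliavin derivative is a standard device. The main new estimate is a bound for the $L^5$ norm of the total field with no loss in $L$ (Proposition \ref{prop:L5}).

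In section \ref{sec:2} we fix the notation and deduce Theorems \ref{teo:main1} and \ref{teo:main2} from Theorems \ref{teo:expl} and \ref{teo:impl}. Section \ref{sec:3} contains the resolvent estimates, and section \ref{sec:4} the reduction to the effective medium. Theorem \ref{teo:impl} is proved in section \ref{sec:5}, and Theorem \ref{teo:expl} in section \ref{sec:6}. Two deterministic lemmas are left to the appendix.

\section{The Born series in Wiener chaos}\label{sec:2}

Implicit constants may depend on $a$, $\varphi$ and $\eps$, but not on $L$ or on the directions. We write $\lambda=L^{-1/2}$, $B_L=LB$, $a_L=a(\cdot/L)$, $\varphi_L=L^3\varphi(L\,\cdot)$ and $e_\theta=e^{ik\theta\cdot x}$. We fix $\rho\ge1$ such that $C$ is supported in $B(0,\rho)$. For functions on $B_L$ we use the normalized norms
\[
|f|_p=\norm{f(L\,\cdot)}_{L^p(B)},\qquad \tn{f}_p=\big(\EE|f|_p^p\big)^{1/p}.
\]
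The notation $Y\prec y$ means that $\norm{Y}_{L^p(\Omega)}\le C_{p,\delta}L^\delta y$ for all $p<\infty$ and $\delta>0$. This relation is stable under products and under maxima of $L^{O(1)}$ variables. For example, $\norm q_\infty\prec\lambda$.

Put $R(\zeta)=(-\Delta-\zeta)^{-1}$, $G(\zeta)=(-\Delta+q-\zeta)^{-1}$ and $G_s=G-R$. These operators have symmetric kernels, and $\norm{G(1+i\eta)}\le1/\eta$. Unless we say otherwise, $\zeta=k^2$.

Take $\chi\in C_c^\infty$ equal to $1$ near $\overline B$, and put $f_\theta=[-\Delta,\chi(\cdot/L)]e_\theta$. Since $u_\theta=e_\theta-G(qe_\theta)$, we have
\begin{equation}\label{eq:uL2}
u_\theta=Gf_\theta\ \text{ on }B_L,\qquad\norm{f_\theta}_2\lesssim L^{1/2},\qquad|u_\theta|_2\lesssim1,\qquad|\nabla u_\theta|_2\prec1 .
\end{equation}
The bound for $|u_\theta|_2$ holds for every realization.

We have $\int qf=\WW_1(Jf)$, where
\begin{equation}\label{eq:J}
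Jf=L\,\varphi_L*\big(a\,f(L\,\cdot)\big),\qquad\norm{Jf}_2\lesssim\lambda\norm f_{L^p(B_L)}\quad(1\le p\le2),
\end{equation}
by Young's inequality. The covariance of $q$ is $K(z,z')=\lambda^2a_L(z)a_L(z')C(z-z')$.

Let $D$ be the Malliavin derivative with respect to the rescaled noise, and let $D^*$ be its adjoint, the Skorokhod integral. Since $\norm G\le L/\eps$ for every real $q$, the functionals that we use are smooth in $q$, with derivatives of polynomial growth in $\norm q_\infty$. The resolvent identity gives
\begin{equation}\label{eq:D}
\begin{gathered}
DG_s(x,y)=-J\big(G(x,\cdot)G(\cdot,y)\big),\qquad Du_\theta(x)=-J\big(G(x,\cdot)u_\theta\big),\\
DA_L(\theta,\omega)=J(u_\theta u_\omega).
\end{gathered}
\end{equation}
We need the following facts \cite[Chapter 1]{Nu}. Here $1<p<\infty$, and $\norm\cdot$ is the $L^2$ norm in the variables of the noise.
\begin{enumerate}
\item[(G1)] $D(Y^{[j]})=(DY)^{[j-1]}$ and $\EE\norm{DY}^2=\sum_jj\,\EE|Y^{[j]}|^2$.
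\item[(G2)] $\EE|Y-\EE Y|^p\lesssim\EE\norm{DY}^p$ and $\EE|D^*h|^p\lesssim\EE\norm h^p+\EE\norm{Dh}^p$.
\item[(G3)] $Y\,\WW_1(h)=D^*(Yh)+\int h\,DY$ for deterministic $h$, and $\EE D^*=0$.
\item[(G4)] If $h(X)=\WW_{j-1}(F(\cdot,X))$, then $D^*h=\WW_j(F)$ and $\EE|D^*h|^2\le j\,\EE\norm h^2$.
\item[(G5)] All the $L^p(\Omega)$ norms are equivalent on each chaos. Hence $Y\mapsto Y^{[j]}$ is bounded from $L^{4/3}(\Omega)$ to $L^2(\Omega)$.
\end{enumerate}
Our kernels are not assumed to be symmetric, so $\EE\,\WW_j(F)\WW_j(F')=\sum_\pi\int F\,(F'\circ\pi)$, where $\pi$ runs over the permutations of the $j$ variables.

We can now define the effective medium. Let
\[
s(\xi,\zeta)=\int C(y)\frac{e^{i\sqrt\zeta|y|}}{4\pi|y|}e^{-i\xi\cdot y}\,dy .
\]
This function is radial in $\xi$, and we denote by $s_0$ its value for $|\xi|=1$ and $\zeta=1$. As in \cite{Me}, polar coordinates on the Fourier side give
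\[
s_0=i\pi S_1-\mathrm{P.V.}\!\int_0^\infty\frac{S_r}{1-r}\,dr,\qquad S_r=\frac{r^2}{(2\pi)^3(1+r)}\int_{\SP}\widehat C(\xi-rv)\,dv .
\]
Therefore $\operatorname{Im}s_0=\sigma\ge0$. We put
\begin{align*}
\alpha_\theta(X)&=\exp\Big(\frac{is_0}2\int_{-\infty}^0a^2(X+t\theta)\,dt-\frac\eps2\,\theta\cdot X\Big),\\
\beta(X,Y)&=\exp\Big(\frac12\int_{[X,Y]}(is_0a^2-\eps)\,d\ell\Big),
\end{align*}
so that $|\alpha_\theta|^2=e^{-\tau_\theta}$ and $|\beta|^2=e^{-\tau}$. The amplitude in Theorem \ref{teo:expl} is
\begin{equation}\label{eq:g}
g_j=(-1)^{j-1}\alpha_\theta(X_1)\alpha_\omega(X_j)\prod_{i=1}^ja(X_i)\widehat\varphi(v_i-v_{i-1})\prod_{i=1}^{j-1}\frac{\beta(X_i,X_{i+1})}{4\pi|X_{i+1}-X_i|}.
\end{equation}
It belongs to $L^2(\RR^{3j})$, since $|X|^{-2}$ is locally integrable.

\begin{proof}[Proof of Theorem \ref{teo:main1}]
By Theorem \ref{teo:impl}, the mean of $A_L$ is negligible, and the terms with $j>N$ contribute $O(1/N)$ to $L^{-2}\EE|A_L|^2$, uniformly in $L$. By Theorem \ref{teo:expl}, it is then enough to find, for each $j$, the limit of
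\[
\EE|\WW_j(F_j)|^2=\sum_\pi\int e^{iL(\Phi_j-\Phi_j\circ\pi)}g_j\,\overline{g_j\circ\pi}.
\]
The identity contributes $\II_j$. If $\pi$ does not preserve the set of pairs $\{i,i+1\}$, some distance appears in the phase with a non-zero coefficient. The integral then tends to zero by Lemma \ref{lem:osc}(i).

The only permutation left is the reversal, for $j\ge2$. For it,
\[
L(\Phi_j-\Phi_j\circ\pi)=\kappa_L\cdot(X_j-X_1).
\]
If $|\kappa_L|\to\infty$, this term tends to zero by the Riemann--Lebesgue lemma. If $\kappa_L\to\kappa$, then $\omega=\theta$ and the reversal changes $v_i$ into $-v_{j-i}$ for $0\le i\le j$. Hence $g_j\circ\pi=g_j$, and the limit is
\[
\int e^{i\kappa\cdot(X_j-X_1)}p_j=\int\cos\big(\kappa\cdot(X_j-X_1)\big)\,p_j.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{teo:main2}]
We use the following result of \cite{NP,PT}. Consider a finite vector of real multiple integrals with symmetric kernels $f$ and convergent covariance matrix. If all the contractions $f\otimes_rf$, with $r$ strictly between $0$ and the order of $f$, tend to zero in $L^2$, then the vector converges in law to a Gaussian vector.

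Split the variables of $F_j$ into two non-empty groups $Y$ and $Z$, and let $T$ be the operator with kernel $F_j(Y,Z)$. The number $\operatorname{tr}(T^*T)^2$ is an integral with an $L^1$ amplitude and phase
\[
\Phi_j(Y,Z)-\Phi_j(Y',Z)+\Phi_j(Y',Z')-\Phi_j(Y,Z').
\]
Some edge of the path joins the two groups, so this phase contains a distance. By Lemma \ref{lem:osc}(i), $\norm T\to0$. A contraction of the symmetrized real or imaginary part of $F_j$ is a finite combination of products of two such operators, their conjugates or their transposes. Each product has Hilbert--Schmidt norm at most $\norm T\norm{g_j}_2$, so the contractions tend to zero.

Also $\EE\,\WW_j(F_j)^2\to0$, because the phase $\Phi_j+\Phi_j\circ\pi$ contains a distance if $j\ge2$, and $\theta+\omega\ne0$ if $j=1$. Thus $\sum_{j\le N}\WW_j(F_j)$ has a circularly symmetric Gaussian limit. Letting $N\to\infty$ with the help of Theorem \ref{teo:impl}, we obtain the first statement.

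The same argument applies to the pair $L^{-1}A_L(\theta,\theta)$, $L^{-1}A_L(\theta',\theta')$ with $\theta'\neq\pm\theta$. In the mixed covariances, a phase without distances is either $(\theta-\theta')\cdot(X_1+X_j)$ or $2(\theta+\theta')\cdot X_1$. So the two limits are independent.

Put $Y_\theta=L^{-2}|A_L(\theta,\theta)|^2$. By Theorem \ref{teo:impl}, $\EE Y_\theta$ is bounded uniformly in $\theta$ and $L$. For fixed $t$, dominated convergence shows that the variance of $\int\psi\min(Y_\theta,t)\,d\theta$ tends to zero. Moreover
\[
\EE(Y_\theta-t)_+=\EE Y_\theta-\EE\min(Y_\theta,t)\longrightarrow\II^B(\theta)\,e^{-t/\II^B(\theta)},
\]
which is uniformly small for large $t$. This proves \eqref{eq:self}.
\end{proof}

\section{From the spherical estimates to the resolvent}\label{sec:3}

For $\eps/L\le\eta\le1$, let $\Gamma_\eta$ be the Fourier multiplier $(||\xi|^2-1|+\eta)^{-1/2}$. The Stein--Tomas theorem \cite[Chapter IX]{St} says that
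\[
\Big\|\int_{\SP}h(v)e^{irv\cdot x}\,dv\Big\|_{L^4(\RR^3)}\lesssim\norm h_{L^2(\SP)},\qquad\tfrac12\le r\le2 .
\]
By interpolation with the trivial $L^\infty$ bound, it also holds in $L^p$ for $p\ge4$. We integrate this estimate in $r$ with the Cauchy--Schwarz inequality, and use the Sobolev embedding for the remaining frequencies. The result is
\begin{equation}\label{eq:ST}
\begin{aligned}
\norm{\Gamma_\eta f}_p&\lesssim(\log L)^{1/2}\norm f_2&&(4\le p\le6),\\
\norm{R(1+i\eta)f}_p&\lesssim\eta^{-1/2}\norm f_2&&(4\le p\le\infty).
\end{aligned}
\end{equation}
In the same way, the bound $\int_{\SP}\widehat C(\xi-rv)\,dv\lesssim(1+|\xi|)^{-2}$ for $r\le2$ gives
\begin{equation}\label{eq:m}
0\le m(\xi):=\frac1{(2\pi)^3}\int\frac{\widehat C(\xi-p)}{||p|^2-1|+\eta}\,dp\lesssim\frac{\log L}{(1+|\xi|)^2}.
\end{equation}

\begin{lemma}\label{lem:NCK}
$\norm{\Gamma_\eta q\Gamma_\eta}\prec(L\eta)^{-1/2}$.
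\end{lemma}

\begin{proof}
The operator $T=\Gamma_\eta q\Gamma_\eta$ is self-adjoint, centred and Gaussian. The non-commutative Khintchine inequality \cite{Bu} states that
\[
\EE\operatorname{tr}T^{2p}\le(2p-1)!!\,\operatorname{tr}(\EE T^2)^p
\]
for integers $p\ge1$. It extends from matrices to operators by compression and Fatou's lemma. We have $\EE T^2=\lambda^2\Gamma_\eta a_L\,m(-i\nabla)\,a_L\Gamma_\eta$. By \eqref{eq:m}, this operator has norm $O((L\eta)^{-1}\log L)$, and its Hilbert--Schmidt norm is $L^{O(1)}$. Hence
\[
\EE\norm T^{2p}\le C_pL^{c}\big((L\eta)^{-1}\log L\big)^{p-2},
\]
with $c$ independent of $p$. The lemma follows by taking $p$ large.
\end{proof}

\begin{proposition}\label{prop:res}
Let $\zeta=1+i\eta$ with $\eps/L\le\eta\le L^{-1/2}$. Then, uniformly in $\eta$ and $x$,
\[
\norm G_{L^2\to L^5}\prec\eta^{-1/2},\qquad\norm{G(\cdot,x)}_2\prec\eta^{-1/2},\qquad\norm{G(\cdot,x)}_{L^2+L^4}\prec1 .
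\]
Moreover, $\sup_{x,y}|G_s(x,y)|\prec1$.
\end{proposition}

\begin{proof}
Write $\Gamma=\Gamma_\eta$. We first show that
\begin{equation}\label{eq:GG}
\norm{\Gamma^{-1}G\Gamma^{-1}}\prec1 .
\end{equation}
Fix a small $\delta>0$ and let $\mu=L^\delta\eta$. By Lemma \ref{lem:NCK}, $\norm{\Gamma_\mu q\Gamma_\mu}\le1/4$ outside an event of probability $O(L^{-N})$, for every $N$. On the exceptional event we use the trivial bound $O(L(1+\norm q_\infty))$ for the norm in \eqref{eq:GG}.

Outside that event, write $-\Delta-1-i\mu=\Gamma_\mu^{-1}U\Gamma_\mu^{-1}$, where $U$ is a multiplier with $|U|\ge2^{-1/2}$. Then
\[
G_*:=G(1+i\mu)=\Gamma_\mu(U+\Gamma_\mu q\Gamma_\mu)^{-1}\Gamma_\mu,
\]
and the middle factor has norm at most $3$. We also have $G=G_*+cG_*^2+c^2G_*GG_*$ with $c=i(\eta-\mu)$. Since $\norm{\Gamma_\mu}^2\le1/\mu$ and $\norm G\le1/\eta$, it follows that $\norm{\Gamma_\mu^{-1}G\Gamma_\mu^{-1}}\lesssim L^\delta$. As $\Gamma^{-1}\le\Gamma_\mu^{-1}$, this proves \eqref{eq:GG}. The first estimate of the statement now follows from \eqref{eq:ST}.

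Separating the frequencies $|\xi|\le2$ from the others, we write $R(\cdot,x)=\Gamma f_x+h_x$, with $\norm{f_x}_2\lesssim(\log L)^{1/2}$ and $\norm{h_x}_2\lesssim1$. By Lemma \ref{lem:NCK}, and since $\norm\Gamma\norm q_\infty\prec1$, we have $\sup_x\norm{\Gamma qR(\cdot,x)}_2\prec1$. Then $G_s=-GqR$ and \eqref{eq:GG} give
\[
G(\cdot,x)=\Gamma f'_x+h_x,\qquad\sup_x\norm{f'_x}_2\prec1 .
\]
This yields the second and third estimates. Finally, $G_s=-RqG$ gives
\[
|G_s(y,x)|\le\norm{\Gamma qR(\cdot,y)}_2\norm{f_x'}_2+\norm q_\infty\norm{R(\cdot,y)}_2\norm{h_x}_2,
\]
and the supremum of the right hand side is $\prec1$.
\end{proof}

\section{Estimates for the averaged double dispersion}\label{sec:4}

Near the diagonal the last bound can be improved. This will allow us to replace $G$ by $R$ whenever two consecutive factors $q$ are paired.

\begin{proposition}\label{prop:loc}
For $\zeta=k^2$ we have
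\[
\Lambda:=\sup\{|G_s(x,y)|:x\in B_L,\ |x-y|\le\rho\}\prec L^{-1/2}.
\]
As a consequence, $\mathcal K:=\sup_{x\in B_L}\lambda^2\norm{G(\cdot,x)}_2^2$ satisfies $\norm{\mathcal K}_{L^p(\Omega)}\lesssim1$ for every $p<\infty$.
\end{proposition}

\begin{proof}
By Proposition \ref{prop:res}, the product $G(x,\cdot)G(\cdot,y)$ has norm $\prec1$ in $L^1+L^{4/3}+L^2$. Thus \eqref{eq:J}, \eqref{eq:D} and (G2) give
\begin{equation}\label{eq:fluct}
|G_s(x,y)-\EE G_s(x,y)|\prec\lambda .
\end{equation}

To estimate the mean we fix $x\in B_L$ and let $\zeta=1+i\eta$ vary in the range of Proposition \ref{prop:res}. Let $K'(z,z')$ be any kernel of size $O(\lambda^2)$ supported in $|z-z'|\le\rho$. By Schur's test, the operator with kernel $K'(z,z')G(z,z')$ has norm $\prec\lambda^2$. Therefore
\begin{equation}\label{eq:three}
\Big|\iint G(y,z)K'(z,z')G(z,z')G(z',x)\,dz\,dz'\Big|\prec\lambda^2/\eta,
\end{equation}
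and the same holds with $R(y,z)$ in place of $G(y,z)$. Gaussian integration by parts in $G_s=-RqG$ gives
\[
\EE G_s(y,x)=\EE\iint R(y,z)K(z,z')G(z,z')G(z',x)\,dz\,dz' .
\]
Hence $|\EE G_s(y,x)|\prec L^{-1/2}$ when $\eta=L^{-1/2}$.

We descend to $\eta=\eps/L$ by means of dilations. Let $q_t(z)=t^2q(x+t(z-x))$. Indicating the potential by a subscript, we have
\[
G_q(x+t(y-x),x;\zeta)=t^{-1}G_{q_t}(y,x;t^2\zeta).
\]
We differentiate at $t=1$ and subtract the same identity for $q=0$:
\begin{equation}\label{eq:euler}
2\zeta\,\partial_\zeta G_s(y,x)=\big(1+(y-x)\cdot\nabla_y\big)G_s(y,x)+(G\dot qG)(y,x),
\end{equation}
where $\dot q=2q+(z-x)\cdot\nabla q$.

Although $\dot q$ is large, only the derivative of the covariance appears in the mean. Indeed, after Gaussian integration by parts, $-\EE(G\dot qG)(y,x)$ is the expectation of the integral in \eqref{eq:three} with
\[
K'=\EE\,\dot q(z)q(z')+\EE\,q(z)\dot q(z')=\big(4+(z-x)\cdot\nabla_z+(z'-x)\cdot\nabla_{z'}\big)K .
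\]
The derivatives that fall on $C$ combine into $(z-z')\cdot\nabla C(z-z')$. Those that fall on $a_L$ produce bounded factors, because $|z-x|\le2L$ on its support. So \eqref{eq:three} applies, and $|\EE(G\dot qG)(y,x)|\prec1$.

Next, $(\Delta_y+\zeta)G_s(y,x)=q(y)G(y,x)$, and the right hand side has norm $\prec\lambda$ in $L^2(B(x,3\rho))$. By interior elliptic regularity, $\EE G_s(\cdot,x)$ has norm $\prec1$ in $H^1(B(x,2\rho))$. Then \eqref{eq:euler} shows that $\partial_\eta\EE G_s(\cdot,x)$ has norm $\prec1$ in $L^2(B(x,2\rho))$. Integrating in $\eta$ from $\eps/L$ to $L^{-1/2}$, we obtain
\[
\norm{\EE G_s(\cdot,x;k^2)}_{L^2(B(x,2\rho))}\prec L^{-1/2}.
\]
Elliptic regularity again, with $H^2\subset L^\infty$, gives the same bound pointwise in $B(x,\rho)$.

Together with \eqref{eq:fluct}, this proves the estimate for each pair $(x,y)$. The function $G_s(\cdot,x)=-GqR(\cdot,x)$ has $H^2$ norm polynomial in $L$ and $\norm q_\infty$. So $G_s$ is H\"older continuous in both variables with a constant of that size. A net of $L^{O(1)}$ points then gives the bound for the supremum.

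For the last statement we use $G-G^*=2i(\eps/L)GG^*$. On the diagonal it gives $(\eps/L)\norm{G(\cdot,x)}_2^2=\operatorname{Im}G(x,x)\lesssim1+\Lambda$.
\end{proof}

The effective potential, its resolvent and its scattering solutions are
\[
\bar q=-\lambda^2s_0a_L^2,\qquad M=(-\Delta+\bar q-k^2)^{-1},\qquad u^0_\theta=e_\theta-M(\bar qe_\theta).
\]
Since $\operatorname{Im}\bar q\le0$, we have $\norm M\le L/\eps$. Then $M=R-R\bar qM$ and \eqref{eq:ST} imply
\begin{equation}\label{eq:M}
\norm M_{L^2\to L^p}\lesssim L^{1/2}\quad(4\le p\le\infty),\qquad\norm M_{L^1\to L^2}\lesssim L^{1/2}.
\end{equation}
For a random function $v$ on $B_L$ we define
\[
(\mathcal Tv)(x)=-D^*J\big(M(x,\cdot)v\big).
\]

\begin{proposition}\label{prop:ren}
We have $u_\theta=u_\theta^0+\mathcal Tu_\theta+E_\theta$, where $|E_\theta|_2\prec L^{-1/2}$ and $|E_\theta|_5\prec L^{-1/10}$.
\end{proposition}

\begin{proof}
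We omit the index $\theta$. The function $u-u^0$ belongs to $H^2$ and equals $-M((q-\bar q)u)$. By (G3) and \eqref{eq:D},
\[
q(z)u(z)=D^*\big(u(z)J\delta_z\big)-\int K(z,z')G(z,z')u(z')\,dz' .
\]
We multiply by $M(x,z)$, integrate in $z$ and write $G=G_s+R$. This gives the stated identity with $E=Mr$, where
\[
r(z)=\int K(z,z')G_s(z,z')u(z')\,dz'+\lambda^2a_L\big(s(-i\nabla,k^2)-s_0\big)(a_Lu)(z).
\]
By Proposition \ref{prop:loc} and \eqref{eq:uL2}, the first term has $L^2$ norm $\lesssim\lambda^2\Lambda L^{3/2}\prec1$.

For the second term, $s$ is radial and Lipschitz, so $|s(\xi,k^2)-s_0|\lesssim||\xi|^2-1|+L^{-1}$. Also
\[
(-\Delta-1)(a_Lu)=(k^2-1-q)a_Lu-2\nabla a_L\cdot\nabla u-(\Delta a_L)u,
\]
which has $L^2$ norm $\prec\lambda L^{3/2}$ by \eqref{eq:uL2}. Therefore $\norm r_2\prec1$. By \eqref{eq:M}, $|E|_2\prec L^{1-3/2}$ and $|E|_5\prec L^{1/2-3/5}$.
\end{proof}

\section{Implicit estimates for the total field}\label{sec:5}

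In this section we prove Theorem \ref{teo:impl}. It is essential that the next bounds lose no factor $L^\delta$.

\begin{proposition}\label{prop:L5}
Uniformly in $\theta$ we have $\tn{u_\theta}_5\lesssim1$ and $\sum_{j\ge1}j\,\tn{u_\theta^{[j]}}_2^2\lesssim1$.
\end{proposition}

\begin{proof}
Write $u=u_\theta$. For functions on $B_L$ put
\[
\mathcal GF(z)=\lambda^2\!\int_{B_L}\!|G(z,z')|^2F(z')\,dz',\qquad\mathcal MF(x)=\lambda^2\!\int_{B_L}\!|M(x,z)|^2F(z)\,dz .
\]
By Schur's test, $|\mathcal GF|_p\le\mathcal K|F|_p$ for every $p$. The second assertion follows at once, since by (G1), \eqref{eq:J} and \eqref{eq:D} the sum is bounded by a constant times $\EE\,\mathcal K|u|_2^2$.

By Lemma \ref{lem:WKB}, $M=M_0+M_1$, where $|M_0(x,z)|\le|x-z|^{-1}$, and the rows and columns of $M_1$ are bounded in $L^2(B_L)$. In the variable $X=x/L$, the part of $\mathcal M$ that comes from $M_0$ is dominated by convolution with $|X|^{-2}$, a function that belongs to $L^{15/11}(2B)$. Young's inequality for this part, and Schur's test for the other one, give
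\begin{equation}\label{eq:young}
|\mathcal MF|_{5/2}\lesssim|F|_{3/2}+L^{-1}|F|_{5/2}.
\end{equation}

Let $h_x=J(M(x,\cdot)u)$. By \eqref{eq:J} and \eqref{eq:D},
\[
\norm{h_x}^2+\norm{Dh_x}^2\lesssim\mathcal M\big(|u|^2+\mathcal G|u|^2\big)(x).
\]
We apply the second inequality of (G2) with $p=5$, integrate in $x$ and use \eqref{eq:young}. We obtain
\[
\tn{\mathcal Tu}_5^5\lesssim\EE\Big[(1+\mathcal K)^{5/2}\big(|u|_3^5+L^{-5/2}|u|_5^5\big)\Big].
\]

By \eqref{eq:uL2} and Proposition \ref{prop:res}, $|u|_5\prec L^{2/5}$. So the last term is negligible, and $\tn u_5$ is finite. For the other term, \eqref{eq:uL2} gives $|u|_3\le|u|_2^{4/9}|u|_5^{5/9}\lesssim|u|_5^{5/9}$. H\"older's inequality and the bounds for $\mathcal K$ then yield $\tn{\mathcal Tu}_5\lesssim1+\tn u_5^{5/9}$. Since $u^0_\theta$ is bounded on $B_L$ by Lemma \ref{lem:WKB}, Proposition \ref{prop:ren} gives
\[
\tn u_5\lesssim1+\tn u_5^{5/9}.
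\]
Hence $\tn u_5\lesssim1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{teo:impl}]
By (G1), \eqref{eq:J} and \eqref{eq:D},
\[
\sum_{j\ge1}j\,\EE|A_L^{[j]}|^2\lesssim\lambda^2L^3\tn{u_\theta}_4^2\tn{u_\omega}_4^2\lesssim L^2 .
\]

To estimate the mean, put $\nu=\theta+\omega$, and let $A(t)$ be the amplitude of the potential $\lambda a(x/L-t\nu)w(x)$. Since $w$ is stationary, this potential has the law of $q(x-Lt\nu)$. Translating a potential by $y$ multiplies its amplitude by $e^{ik\nu\cdot y}$. Therefore
\[
\EE A(t)=e^{ikLt|\nu|^2}\EE A_L .
\]
On the other hand, $A^{(N)}(0)$ is a finite sum of terms of the form
\[
\int u_\omega\,q_1Gq_2\cdots Gq_l\,u_\theta,\qquad1\le l\le N,
\]
where each $q_i$ is supported in $B_L$ and $\norm{q_i}_\infty\prec\lambda$. By \eqref{eq:uL2}, each term is $\prec L^3\lambda^lL^{l-1}\le L^{2+N/2}$. Comparing the $N$-th derivatives at $t=0$ we obtain $|\nu|^{2N}|\EE A_L|\prec L^{2-N/2}$, and $N$ is arbitrary.
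\end{proof}

\section{The renormalized multiple dispersion terms}\label{sec:6}

We now prove Theorem \ref{teo:expl}. We first identify each chaos of the total field. For $X\in B$ put $\Psi^\theta_0(X)=\theta\cdot X$ and $b^\theta_0(X)=\alpha_\theta(X)$. For $j\ge1$ define
\begin{align*}
\Psi_j^\theta(Z_1,\dots,Z_j;X)&=\Psi_{j-1}^\theta(Z_1,\dots,Z_{j-1};Z_j)+|X-Z_j|,\\
b_j^\theta(Z_1,\dots,Z_j;X)&=-b^\theta_{j-1}(Z_1,\dots,Z_{j-1};Z_j)\,a(Z_j)\,\widehat\varphi\big(\nabla_{Z_j}\Psi_j^\theta\big)\frac{\beta(Z_j,X)}{4\pi|X-Z_j|}.
\end{align*}
By induction, $\sup_{X\in B}\norm{b_j^\theta(\cdot\,;X)}_2<\infty$.

\begin{lemma}\label{lem:chaos}
Let $\theta_L\to\theta$. Put $H_j=e^{iL\Psi_j^{\theta_L}}b_j^\theta$ and $U_j(X)=\WW_j(H_j(\cdot\,;X))$. Then, for each $j\ge0$,
\[
u_{\theta_L}^{[j]}(L\,\cdot)-U_j\longrightarrow0\quad\text{in }L^4(B\times\Omega).
\]
\end{lemma}

\begin{proof}
Write $u=u_{\theta_L}$. We begin with the convergence in $L^2(B\times\Omega)$. By Proposition \ref{prop:ren}, up to errors that tend to zero in that space,
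\[
u^{[0]}=u^0_{\theta_L},\qquad u^{[j]}=\mathcal Tu^{[j-1]}.
\]
The case $j=0$ is then contained in Lemma \ref{lem:WKB}.

Let $j\ge1$. By (G4), \eqref{eq:J} and \eqref{eq:M}, on functions with values in the chaos of order $j-1$ the operator $\mathcal T$ has norm $O(\sqrt j)$ for $\tn\cdot_2$. By Lemma \ref{lem:WKB}, replacing $M$ by $M_0$ changes it by an operator of norm $O(\lambda\sqrt j)$. So, by the induction hypothesis, we may replace $u^{[j-1]}$ by $U_{j-1}$ and $M$ by $M_0$. By \eqref{eq:J} and (G4), what results is the integral $\WW_j$ of the kernel
\[
-\varphi_L*_{Z_j}\Big(e^{iL\Psi_j^{\theta_L}}\,b_{j-1}^\theta(Z_1,\dots,Z_{j-1};Z_j)\,a(Z_j)\frac{\beta(Z_j,X)}{4\pi|X-Z_j|}\Big).
\]
By Lemma \ref{lem:osc}(ii), this kernel differs from $H_j$ by $o(1)$ in $L^2(\RR^{3j}\times B)$. This completes the induction.

Both $u^{[j]}(L\,\cdot)$ and $U_j$ are bounded in $L^5(B;L^2(\Omega))$, the first one by Proposition \ref{prop:L5}. By interpolation their difference tends to zero in $L^4(B;L^2(\Omega))$. We conclude with (G5).
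\end{proof}

Let $H_j$, $U_j$ be the functions associated with the constant sequence $\theta$, and let $H_j'$, $U_j'$ be those associated with $\omega_L$.

\begin{lemma}\label{lem:prod}
For each $m\ge0$, in $L^2(B\times\Omega)$,
\[
(u_\theta u_{\omega_L})^{[m]}(LX)=\sum_{i+i'=m}\WW_m\big(H_i(\cdot\,;X)\otimes H'_{i'}(\cdot\,;X)\big)+o(1).
\]
\end{lemma}

\begin{proof}
Write $u=u_\theta$, $u'=u_{\omega_L}$ and $u_{\le N}=\sum_{i\le N}u^{[i]}$, with $N\ge m$. The product of $u_{\le N}$ and an element of the chaos of order $m$ has order at most $N+m$. Hence
\[
(uu')^{[m]}=\big((u-u_{\le N})u'\big)^{[m]}+\big(u_{\le N}\,u'_{\le N+m}\big)^{[m]}.
\]

Let $t(x)=\norm{(u-u_{\le N})(x)}_{L^2(\Omega)}$. By Proposition \ref{prop:L5}, $|t|_2\lesssim N^{-1/2}$ and $|t|_5\lesssim1$, so $|t|_4\lesssim N^{-1/12}$. By (G5), the first term has $L^2(\Omega)$ norm at most $C_m\,t(x)\norm{u'(x)}_{L^4(\Omega)}$. Thus its $\tn\cdot_2$ norm is $O(N^{-1/12})$, uniformly in $L$.

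In the second term, Lemma \ref{lem:chaos} allows us to replace the factors by sums of the functions $U_i$ and $U'_{i'}$. By the product formula for multiple integrals, $U_iU'_{i'}$ is $\WW_{i+i'}(H_i\otimes H'_{i'})$ plus the integrals of finitely many contractions. In a contraction, a non-empty group $Y$ of variables of $H_i$ is identified with a group of variables of $H'_{i'}$ and integrated. Call $Z$ the other variables, including $X$.

The squared $L^2$ norm of the contraction is an integral in $(Y,Y',Z)$ with an $L^1$ amplitude. Its phase is $\Psi(Y,Z)-\Psi(Y',Z)$, where $\Psi=\Psi_i^\theta+\Psi_{i'}^{\omega_L}$. All the distances in $\Psi$ have positive coefficients, and at least one of them involves $Y$. So Lemma \ref{lem:osc}(i) shows that the contractions tend to zero. We finish by letting first $L\to\infty$ and then $N\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{teo:expl}]
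By (G1), \eqref{eq:J} and \eqref{eq:D},
\[
L^{-1}DA_L^{[j]}=\varphi_L*\Big(a\,(u_\theta u_{\omega_L})^{[j-1]}(L\,\cdot)\Big).
\]
We insert Lemma \ref{lem:prod}, and apply Lemma \ref{lem:osc}(ii) to the convolution in $X$. Up to $o(1)$ in $L^2(\RR^3\times\Omega)$, we obtain
\[
\sum_{i+i'=j-1}\WW_{j-1}\Big(a(X)\,\widehat\varphi\big(\nabla_X(\Psi_i^\theta+\Psi^\omega_{i'})\big)\,H_i(Z;X)\,H'_{i'}(Z';X)\Big).
\]
Since $\widehat\varphi$ is even and $\beta$ is symmetric, the kernel in the term of index $i$ is
\[
F_j(Z_1,\dots,Z_i,X,Z'_{i'},\dots,Z'_1).
\]
The sum runs over all the possible positions of $X$, so it equals $D\WW_j(F_j)$ evaluated at $X$. By (G1), $D/\sqrt j$ is an isometry on the chaos of order $j$, and the theorem follows.
\end{proof}

\section{Further remarks}\label{sec:rem}

The limits in Theorem \ref{teo:main1} remain finite without absorption. Integrate \eqref{eq:p} in polar coordinates, starting from $X_j$, and bound the last factor $\widehat C$ by its supremum. This gives
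\[
\II_j\lesssim\big(1-e^{-2\sigma\norm a_\infty^2}\big)^{j-1},
\]
uniformly for $0\le\eps\le1$. By dominated convergence and a diagonal argument, for given $\theta$ and $\omega_L$, formulas \eqref{eq:out} and \eqref{eq:cone} also hold if $\eps=\eps_L$ tends to zero slowly enough. The weights are then those with $\eps=0$.

We have not proved the theorems when $\eps=0$ from the start, that is, for real $k$ before the limit is taken. Absorption provides the bound $\norm G\le L/\eps$. Without it one would have to exclude, with high probability, resonances at distance $o(1/L)$ from the energy. We have also used that the potential is Gaussian and that the dimension is three, and our argument gives no rate of convergence.

\appendix
\section{Some technical results}

By a phase we mean a function on $(\RR^3)^N$ of the form
\[
\Psi=\ell+\sum_{i<l}c_{il}|X_i-X_l|,
\]
with $\ell$ a real linear form and $c_{il}\in\RR$. If some $c_{il}\ne0$, then $\Psi$ is not identically zero, since it fails to be differentiable at the generic points of $\{X_i=X_l\}$.

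\begin{lemma}\label{lem:osc}
Let $\Psi$ be a phase and $\Psi_L=\Psi+\ell_L$, where the real linear forms $\ell_L$ tend to zero.
\begin{enumerate}
\item[(i)] If $\Psi\not\equiv0$ and $\gamma\in L^1$, then $\int e^{iL\Psi_L}\gamma\to0$.
\item[(ii)] If $\gamma\in L^2$, then $\varphi_L*_{X_i}(e^{iL\Psi_L}\gamma)-e^{iL\Psi_L}\,\widehat\varphi(\nabla_{X_i}\Psi)\,\gamma\to0$ in $L^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
The set $O$ of configurations of distinct points is open, connected and of full measure, and $\Psi$ is real analytic in $O$. In case (i), $\Psi$ is not constant, because it is continuous and $\Psi(0)=0$. So $\nabla\Psi\neq0$ in an open subset of $O$ of full measure. By density we may assume that $\gamma$ is smooth and compactly supported in that subset, and then one integration by parts suffices.

In (ii) the operators are uniformly bounded in $L^2$, so we may take $\gamma\in C_c^\infty(O)$. The convolution is the integral against $\varphi(t)\,dt$ of $e^{iL\Psi_L}\gamma$ with $X_i$ replaced by $X_i-t/L$. The claim follows from Taylor's formula.
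\end{proof}

\begin{lemma}\label{lem:WKB}
Let $M_0(x,y)=e^{i|x-y|}\beta(x/L,y/L)/(4\pi|x-y|)$. Uniformly in $y\in B_L$ and $\theta\in\SP$,
\begin{gather*}
\norm{M(\cdot,y)-M_0(\cdot,y)}_{L^2(B_L)}\lesssim1,\\
\sup_{B_L}|u^0_\theta|\lesssim1,\qquad\big|u_\theta^0-e^{i\theta\cdot x}\alpha_\theta(x/L)\big|_2\lesssim L^{-1}.
\end{gather*}
Both kernels $M$ and $M_0$ are symmetric.
\end{lemma}

\begin{proof}
Symmetry is clear. Put $r=|x-y|$ and
\[
\beta_1(x)=\exp\Big(-\frac i2\int_{[y,x]}\bar q\,d\ell\Big).
\]
Then $|\beta_1|\le1$ and $\partial_r\beta_1=-\frac i2\bar q\beta_1$. For $r\le2L$ the exponent is $r/L$ times a smooth function of $x/L$. For $r\ge2L$ it is a smooth function of $(x-y)/r$. Hence $|\Delta\beta_1|\lesssim L^{-2}+(Lr)^{-1}$. A direct computation gives
\begin{gather*}
(-\Delta+\bar q-k^2)\big(R(\cdot,y)\beta_1\big)=\delta_y+f,\\
f=R(\cdot,y)\big((1-k-i/r)\,\bar q\beta_1-\Delta\beta_1\big).
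\end{gather*}
Thus $|f|\lesssim e^{-\eps r/3L}(L^{-2}r^{-1}+L^{-1}r^{-2})$. The norms of $f$ in $L^1(r\le1)$ and in $L^2(r\ge1)$ are $O(1/L)$. By \eqref{eq:M} and $\norm M\lesssim L$, the function $M(\cdot,y)-R(\cdot,y)\beta_1=-Mf$ is $O(1)$ in $L^2$. Since $k=1+i\eps/2L+O(L^{-2})$, on $B_L$ we have $R(\cdot,y)\beta_1=M_0(\cdot,y)(1+O(1/L))$. This proves the first estimate.

Now put $\alpha_1(x)=\exp(-\frac i2\int_{-\infty}^0\bar q(x+t\theta)\,dt)$. We have
\[
(-\Delta+\bar q-k^2)(e_\theta\alpha_1)=e_\theta\big((1-k)\bar q\alpha_1-\Delta\alpha_1\big)=:f' .
\]
Both $f'$ and $e_\theta(\alpha_1-1)$ are supported in the half cylinder $B_L+\RR_+\theta$, along which $e_\theta$ decays exponentially on the scale $L$. Also $|f'|\lesssim L^{-2}|e_\theta|$, so $\norm{f'}_2\lesssim L^{-1/2}$. Therefore $u^0_\theta-e_\theta\alpha_1=-Mf'$, which is $O(1)$ in $L^\infty$ and $O(L^{1/2})$ in $L^2$. Finally, $e_\theta\alpha_1=e^{i\theta\cdot x}\alpha_\theta(x/L)+O(1/L)$ on $B_L$.
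\end{proof}

\end{document}
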